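# Convergence of High Temperature Expansions under a Spectral Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partition function of every quartic fermionic Hamiltonian has no zeros in a disc whose radius is a universal constant divided by the spectral norm of the coupling tensor. No locality, summability or randomness is assumed. In particular, the high temperature expansion of an Ising model, or of any spin ½ quantum system with pair interaction $J$ and no field, converges when $\beta$ times the operator norm of $J$ is small. The result yields deterministic approximation algorithms, analyticity for dipolar quantum magnets, and the nonperturbative melonic limit of a fermionic tensor model at high temperature. The norm cannot be weakened.

**Table of Contents**

I. Introduction
II. Spectral Norms and the Main Estimates
III. The Sum of the Irreducible Graphs
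IV. Partition Functions
V. Applications and Optimality
Appendix A. Pauli Bounds
References
Notation

## I. Introduction

In a Clifford algebra with generators $\psi_1,\dots,\psi_N$, an antisymmetric tensor $T$ determines a Hamiltonian and a partition function,
$$V_T=\sum T_{abcd}\,\psi_a\psi_b\psi_c\psi_d,\qquad Z(\lambda)=\operatorname{tr}e^{-\lambda V_T}.$$
Spins are bilinear in fermions, so every pair interaction $\sum J^{\alpha\alpha'}_{xy}\sigma^\alpha_x\sigma^{\alpha'}_y$ is of this form. The high temperature expansion of $\log Z$ converges up to the first zero of $Z$.

Cluster expansions and their relatives exclude zeros when the $\ell^1$ norm $|\lambda|\max_x\sum_y|J_{xy}|$ is small [I, HMS, BaBa]. Mean field theory suggests that the relevant quantity is the operator norm of $J$. This can be smaller by a factor of order $\sqrt N$. For dipolar forces it stays bounded, while the $\ell^1$ norm diverges with the volume.

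We show that the operator norm suffices (Corollary II.7), and that its natural extension to tensors suffices for all quartic Hamiltonians (Theorem II.3). To our knowledge this was open even for the Ising model. The closest earlier results are of three kinds.

- For classical spins at real temperature, a spectral condition implies logarithmic Sobolev and Poincaré inequalities [BB, EKZ]. These arguments use the positivity of the Gibbs measure.
- For independent random couplings the high temperature phase is controlled in [ALR, FZ]. Zeros are excluded with high probability in [BHLLR] for spin glasses and in [Z] for the Sachdev–Ye–Kitaev model.
- The classical dipole gas is treated in [GK, BY] by a multiscale analysis based on the scaling of the dipole kernel.

Our result is deterministic and includes quantum systems. Its constant is small, and we do not reach the explicit real temperature thresholds of [BB, EKZ].

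Our starting point is the method of Feldman, Knörrer and Trubowitz [FKT1, FKT2]. They remove vacuum graphs by growing each diagram from the observable, one generation of vertices at a time. Connecting lines cost a *contraction bound*. The other lines are summed with their signs, so that the Pauli principle cancels the factorial number of diagrams, and they cost an *integral bound*. For the spectral norm, the contraction bound is just the operator norm of the covariance. However, there is no integral bound uniform in $N$, because partial traces are not controlled by the spectral norm.$^{(1)}$

We therefore refine the generations into an ordering in which every vertex has an earlier and a later neighbour. Then no trace is ever taken. Such orderings are classical [LEC], and related ones are used to bound individual graphs in [MS]. The main new step is to select the ordering by a partition of unity that is a product of local factors (Proposition III.5), so that all graphs can still be summed at once. Their sum becomes a matrix element of an evolution in a fermionic Fock space. The Pauli principle bounds the generator by the number operator, and an energy estimate finishes the proof.

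The results are stated in §II. The estimate on graphs is proved in §III and applied to partition functions in §IV. Applications and a converse are in §V. The notation is tabulated at the end.

$^{(1)}$ For the usual determinant bounds see [PS]. For a different way around a large $L^1$ norm, based on Hadamard's inequality, see [DMR].

## II. Spectral Norms and the Main Estimates

Throughout, $c$ and $K$ denote positive universal constants whose values may change.

### II.1 The spectral norm

**Definition II.1.** Let $T=(T_{k_1\cdots k_p})$, $p\ge2$, be a finite array of complex numbers. Its index positions are called legs. For a nonempty proper subset $I$ of the legs, let $T_I$ be the matrix whose rows are indexed by the legs in $I$ and whose columns are indexed by the other legs. The *spectral norm* $\|T\|$ is the largest of the operator norms of the matrices $T_I$. We write $\|T\|_2$ for the Euclidean norm.

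The spectral norm is unchanged by complex conjugation and by permutation of the legs. Hence antisymmetrization, denoted Ant, does not increase it. It obeys $\|T\|\le\|T\|_2$. If $T,T'$ have the same number of legs and $T\otimes T'$ is formed leg by leg, then $\|T\otimes T'\|\le\|T\|\|T'\|$.

**Lemma II.2.** *Let $T''$ be obtained by contracting one or more legs of $T$ with legs of $T'$, leaving at least one leg of each. Then $\|T''\|\le\|T\|\|T'\|$.*

**Proof.** Fix $I$. There are remaining legs, one of $T$ and one of $T'$, on opposite sides of $I$. After a transposition, $T$ has a column leg and $T'$ has a row leg. Then $T''_I$ is a product of two maps, each tensored with an identity. In the first, $T$ maps its column legs to its other legs. In the second, $T'$ maps its column legs and contracted legs to its row legs. ∎

### II.2 Quartic Hamiltonians

Let $\psi_a=\psi_a^*$ and $\{\psi_a,\psi_b\}=\delta_{ab}$. Let $\operatorname{tr}$ be the normalized trace, which vanishes on nonempty products of distinct generators. For a complex antisymmetric matrix $u$ set
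$$M_u=\sum u_{ab}\psi_a\psi_b,\qquad Z(T,u)=\operatorname{tr}e^{-V_T-M_u}.$$

**Theorem II.3.** *For every $N$ and all complex antisymmetric $T,u$ with $\|T\|<c$ and $\|u\|_2<c$, we have $Z(T,u)\neq0$. The logarithm that vanishes at the origin obeys*
$$|\log Z(T,0)|\le KN\|T\|^2,\qquad |\log Z(T,u)-\log Z(T,0)|\le K\|u\|_2^2 .$$

By Cauchy's estimate, the second inequality bounds the susceptibility of every bilinear observable with $\|u\|_2=1$, uniformly in $N$.

A large quadratic term generates a mean field, and this needs one more hypothesis.

**Definition II.4.** Let $h$ be Hermitian and antisymmetric. Let $\mathcal A$ be the space of complex antisymmetric matrices that commute with all real orthogonal transformations preserving $h$ and $T$. Set $T[\gamma]_{ab}=\sum_{c,d}T_{abcd}\gamma_{cd}$. We call $\mathfrak h$ a *Hartree bound* if $\|T[\gamma]\|\le\mathfrak h\|\gamma\|$ for all $\gamma\in\mathcal A$.

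**Theorem II.5.** *Let $\beta>0$, let $g\ge0$ be the distance from the spectrum of $h$ to zero, and set $m=(\pi^2\beta^{-2}+g^2)^{1/2}$. Let $\mathfrak h$ be a Hartree bound. Then $Z(\lambda)=\operatorname{tr}e^{-\beta(M_h/2+\lambda V_T)}$ has no zeros in the disc $|\lambda|(\|T\|+\mathfrak h)<c\,m$. In this disc*
$$\big|\log\big(Z(\lambda)/Z(0)\big)\big|\le K\beta N|\lambda|(\|T\|+\mathfrak h).$$

If $g>0$, the radius is bounded below uniformly in the temperature.

**Example II.6 (Pair interactions).** Put $q$ generators $\psi_{xa}$ at each site $x$, and consider
$$\sum_{x\ne y}J_{xab,ycd}\,\psi_{xa}\psi_{xb}\psi_{yc}\psi_{yd},$$
with $J$ antisymmetric in $ab$ and in $cd$. Let $E$ be the three-legged tensor whose nonzero entries are $E_{xa,\,xb,\,xab}=1$. Then $\|E\|=\sqrt q$. The tensor $T$ is obtained by joining two copies of $E$ through the matrix $J$ and antisymmetrizing. By Lemma II.2, $\|T\|\le q\|J\|$.

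If $h$ and $J$ are translation invariant on a discrete torus, then $q\|J\|$ is also a Hartree bound. Indeed, $T[\gamma]$ is an average of direct and exchange terms. An exchange term joins the two copies of $E$ through both $J$ and $\gamma$, so its norm is at most $q\|J\|\|\gamma\|$. A direct term is block diagonal. Its blocks are obtained by applying $J$ or its transpose to the constant vector $y\mapsto(\gamma_{yc,yd})_{c,d}$. They are all equal, and so have norm at most $\sqrt q\,\|J\|\|\gamma\|$.

**Corollary II.7.** *Consider $N$ spins ½ and a complex $3N\times3N$ matrix $J$ with $J_{xx}=0$ and $\|J\|<c$. Then*
$$\operatorname{Tr}\exp\Big(\sum J^{\alpha\alpha'}_{xy}\sigma_x^\alpha\sigma_y^{\alpha'}+\sum b_x^\alpha\sigma^\alpha_x\Big)\ne0$$
*for all complex $b$ with $\|b\|_2<c$. If $J$ is translation invariant on a discrete torus, the same holds for every real uniform field $b$, however large.*

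**Proof.** With $q=3$, the operators $\sigma_x^\alpha=-i\sum_{a,b}\epsilon_{\alpha ab}\psi_{xa}\psi_{xb}$ obey the Pauli relations, and $\operatorname{tr}$ restricts to the normalized trace of the spin system. Example II.6 gives $\|T\|\le6\|J\|$. In the invariant case it also gives $\mathfrak h=6\|J\|$. Apply Theorems II.3 and II.5. ∎

**Remark II.8.** Some restriction on the field is necessary. The Ising weight $\exp[(1+\lambda n^{-1/2}s_0)\sum_{x=1}^ns_x]$ has $\|J\|\le|\lambda|$. Its partition function is proportional to $\sum_\pm\cosh^n(1\pm\lambda/\sqrt n)$, which has an imaginary zero of order $n^{-1/2}$.

### II.3 An estimate on irreducible graphs

Let $\xi_k$ be finitely many Grassmann variables, and let $d\mu_C$ be the Gaussian integral with complex antisymmetric covariance $C$. Set $W=\sum T_{abcd}\xi_a\xi_b\xi_c\xi_d$ and $\xi(f)=\sum f_k\xi_k$. Wick's rule expresses
$$\int\xi(f)\,\xi(g)\,W^n\,d\mu_C$$
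as a sum over pairings, which we call *graphs*. A graph has $n$ vertices, each with legs numbered $1,\dots,4$. It also has two *terminals* $\mathsf s,\mathsf t$, which have one leg each and carry $f$ and $g$. By parity, the two terminals lie in the same component.

A graph with $n\ge1$ is *irreducible* if no edge joins a vertex to itself and if, after the removal of any one vertex, every other vertex is still connected to a terminal. In this case $n\ge2$, and the terminals are attached to different vertices. Let $G_n(f,g)$ be $1/n!$ times the sum of the values of the irreducible graphs.

**Theorem II.9.** *Set $(T_f)_{bcd}=\sum_{k,a}f_kC_{ka}T_{abcd}$. For all $n\ge2$,*
$$|G_n(f,g)|\le K^n\,\|C\|^{2n-1}\,\|T\|^{n-2}\,\|T_f\|_2\,\|T_g\|_2 .$$

## III. The Sum of the Irreducible Graphs

### III.1 An ordering procedure

Fix an irreducible graph. The *generation* $\delta(v)$ of a vertex or terminal is one plus its distance from $\{\mathsf s,\mathsf t\}$. The *parent edge* of a vertex $i$ is the first edge at $i$ that leads to generation $\delta(i)-1$, and $p(i)$ is its other end. "First" always refers to the leg numbers at $i$.

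**Definition III.1.** In each round $r=1,2,\dots$, every vertex and terminal $v$ receives a *letter* $\ell_r(v)\in\mathbb Z\setminus\{0\}$. An edge is *cut* in the first round in which its ends receive different letters. It is then oriented from the smaller letter, its tail, to the larger letter, its head. A vertex is *free* in round $r$ if none of its edges was cut in an earlier round. The letters obey the following rules.

**(R0)** $\ell_r(\mathsf s)=-1$ and $\ell_r(\mathsf t)=1$.

**(R1)** If $i$ is not free, then $\ell_r(i)=\pm\delta(i)$. If its parent edge is already cut, the sign is a fresh fair coin. Otherwise the sign is $+$ if $i$ is the tail of the first of its cut edges, and $-$ if it is the head.

**(R2)** If $i$ is free, let $j$ be its first neighbour with maximal $|\ell_r(j)|$. Then
$$\ell_r(i)=\begin{cases}\ell_r(j)-\operatorname{sgn}\ell_r(j)&\text{if }|\ell_r(j)|\ge|\ell_r(p(i))|+2,\\ \ell_r(p(i))&\text{otherwise.}\end{cases}$$

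**Lemma III.2.** *Given the letters prescribed by (R0) and (R1), the equations (R2) have exactly one solution. The function $u=|\ell_r|$ obeys $u\le\delta$, and it changes by at most one along every edge.*

**Proof.** At the free vertices,
$$u(i)=\max\Big\{u(p(i)),\ \max_{j\sim i}u(j)-1\Big\},\tag{III.1}$$
and elsewhere $u=\delta$. The right side is monotone in $u$ and preserves $1\le u\le\delta$. Iteration from $u=\delta$ therefore decreases to a solution.

Suppose that $u,u'$ are two solutions and $\max(u-u')>0$. Among the maximizers choose $i$ with the largest $u(i)$, and among these choose the smallest generation. This $i$ is free. A neighbour that attains the maximum in (III.1) for $u$ also maximizes $u-u'$. It has either a larger value of $u$, or the same value and a smaller generation. This is a contradiction.

The signs are determined recursively. Indeed, (R2) copies the sign from a neighbour with larger $u$, or with equal $u$ and smaller generation.

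Finally let $j\sim i$. If $i$ is free, (III.1) gives $u(i)\ge u(j)-1$. Otherwise $u(i)=\delta(i)\ge\delta(j)-1\ge u(j)-1$. ∎

**Lemma III.3.**

*(i) Let $r$ be the first round in which an edge at the vertex $i$ is cut. By the end of round $r+1$ its parent edge is cut, and $i$ is the head of one cut edge and the tail of another.*

*(ii) Both terminal edges are cut by the end of round 2.*

*(iii) Almost surely, every edge is eventually cut.*

**Proof.** (i) Suppose that the parent edge is cut in round $r$. Then the first case of (R2) applies, so $\ell_r(i)$ lies strictly between $\ell_r(p(i))$ and $\ell_r(j)$.

Otherwise (R1) gives $\ell_{r+1}(i)=\pm\delta(i)$, whereas $|\ell_{r+1}(p(i))|\le\delta(i)-1$. So $i$ becomes the head of its parent edge if the sign is $+$, and the tail if it is $-$. By the choice of sign, $i$ already plays the opposite role on another edge.

(ii) In round 1 every vertex copies the letter of its parent. Since the terminals are connected, some edge has the letters $-1$ and $1$. Let $v$ be its end with letter $-1$. If $v=\mathsf s$, the edge at $\mathsf s$ is cut. Otherwise the chain of parents of $v$ ends at $\mathsf s$, and $|\ell_2(v)|=\delta(v)$. Lemma III.2 forces $|\ell_2|=\delta$ along the whole chain, so the edge at $\mathsf s$ is cut in round 2. The same argument applies to $\mathsf t$.

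(iii) Suppose that some edge is uncut after round $r\ge2$. Let $X$ be its component in the graph of uncut edges. Then $X$ has at least two vertices and no terminal. A free vertex of $X$ has all its neighbours in $X$. By irreducibility, $X$ therefore contains two vertices that are not free. By (i), their signs in round $r+2$ are independent coins. If these differ, an edge of $X$ has been cut by the end of that round. So every two rounds cut a new edge with conditional probability at least $1/2$. ∎

### III.2 A partition of unity

**Definition III.4.** Consider a run of the procedure in which all edges are cut. The *species* of an edge consists of

- the round $r$ in which it is cut;
- the $r-1$ letters shared by its ends before that round;
- for each of its tail and head, the letter in round $r$, the generation and the leg number.

The *type* of a vertex or terminal lists, for each leg, the species of the edge and whether the leg is its tail or its head. We use only types that occur in some such run on some irreducible graph.

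For a vertex type $\theta$, let $r_-$ and $r_+$ be the smallest and largest of its four rounds, and let $r_p$ be the round of its parent edge. Its *spread* and *weight* are
$$d(\theta)=r_+-r_-,\qquad w(\theta)=2^{-(r_+-r_p)}\le2^{1-d(\theta)}.$$
Its *word* is the sequence of its own letters in rounds $1,\dots,r_+$. Terminal types have words in the same way.

A *decoration* of an arbitrary graph assigns a type to each vertex and terminal, so that the two legs of every edge carry the same species, one as tail and one as head.

A vertex type records the generations of the neighbours, and the letters of each neighbour up to the round in which the connecting edge is cut. Consequently the choice of parent edge, the rule (R2) in rounds $r\le r_-$, and the forced sign in (R1) are properties of the type alone. They hold at every vertex of every decoration.

**Proposition III.5.** *For every graph with $n\ge1$ vertices,*
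$$\sum_{\text{decorations}}\ \prod_{i=1}^nw(\theta_i)=\begin{cases}1&\text{if the graph is irreducible,}\\0&\text{otherwise.}\end{cases}$$

**Proof.** In a decoration, the word at the tail of each edge lexicographically precedes the word at its head. So the orientation has no directed cycle. By Lemma III.3.i every vertex has an incoming and an outgoing edge. Hence every vertex lies on a simple directed path from one terminal to the other, and the graph is irreducible.

Now fix an irreducible graph. By Lemma III.3.iii the procedure almost surely produces a decoration. It suffices to show that each decoration $D$ is produced with probability $\prod_iw(\theta_i)$.

The generations recorded in $D$ are positive integers and equal one at the terminals. They change by at most one along edges, and every vertex has a neighbour in the preceding generation. They are therefore the true generations.

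Let $\mathcal E$ be the event that, for all $i$ and $r_p(i)<r\le r_+(i)$, the coin of $i$ in round $r$ shows the sign recorded in $D$. Its probability is $\prod_iw(\theta_i)$, and it is necessary for producing $D$.

Assume $\mathcal E$, and assume that the procedure agrees with $D$ before round $r$. The free vertices are then those with $r_-\ge r$. By (R1) and $\mathcal E$, the other vertices with $r_+\ge r$ receive their recorded letters. Every neighbour of a free vertex has a recorded letter in round $r$, and the recorded letters satisfy (R2). By the uniqueness in Lemma III.2, the free vertices also receive their recorded letters. By induction the procedure produces $D$. ∎

**Lemma III.6.** *Set $B_d=2\cdot60^3(2d+1)^3$.*

*(i) The four species in a vertex type are distinct.*

*(ii) A given species belongs to at most $2^dB_d$ vertex types of spread $d$. Its round equals $r_+$ in at most $B_d$ of them.*

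*(iii) Each terminal has at most 120 types.*

**Proof.** (i) A vertex cannot be both tail and head of one species, since the two ends have different letters in the same round. It cannot carry the same end twice, since the leg number is recorded.

(ii) Let $r$ be the round of the given species. Choosing its tail or head fixes the leg number, the generation $\delta$ and the first $r$ letters of the word. There are at most $(2d+1)^3$ choices for the other three rounds. The remaining letters are $\pm\delta$, which gives $2^{r_+-r}$ choices. At the far end of each of the other three edges there are at most 5 letters (Lemma III.2), 3 generations and 4 leg numbers.

(iii) There are two possible rounds, and at most 60 choices at the far end. ∎

### III.3 Proof of Theorem II.9

By homogeneity we may assume $\|C\|=\|T\|=1$. We first prove that
$$|G_n(f,g)|\le K^n\qquad\text{for unit vectors }f,g.\tag{III.2}$$

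*Representation in Fock space.* Fix a type for each terminal and a finite set $\Theta$ of vertex types. For every species $\kappa$ that occurs and every index $k$, introduce fermionic annihilation and creation operators $a_{\kappa,k},a^*_{\kappa,k}$. Let $\Omega$ be the vacuum, and set $\mathcal N_\kappa=\sum_ka^*_{\kappa,k}a_{\kappa,k}$. On a leg of species $\kappa$ make the replacement
$$\xi_k\longmapsto a^*_{\kappa,k}\ \text{ at a tail},\qquad \xi_k\longmapsto\sum_lC_{kl}\,a_{\kappa,l}\ \text{ at a head}.$$
For each $\theta\in\Theta$ this turns $W$ into an even operator $W_\theta$. It turns $\xi(f)$ and $\xi(g)$ into operators of norm at most one.

Arrange these two operators and the factors $e^{zw(\theta)W_\theta}$, $\theta\in\Theta$, from right to left in the lexicographic order of their words. Break ties arbitrarily. Let $F(z)$ be the vacuum expectation of the product.

All creation operators of a given species stand to the right of all its annihilation operators. So Wick's rule contracts two legs exactly when they are the tail and the head of the same species, and the contraction is then the Grassmann covariance. Thus, up to one overall sign, the coefficient of $z^n$ in $F$ is
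$$\frac1{n!}\sum_{\text{graphs }\Gamma}\operatorname{Val}(\Gamma)\sum_D\prod_iw(\theta_i).\tag{III.3}$$
Here $D$ runs over the decorations of $\Gamma$ with the given terminal types and with vertex types in $\Theta$.

*A bound on the generators.* For each vertex type $\theta$ choose a leg such that the other three include both a head and a tail. Let $\kappa(\theta)$ be its species. If $d=d(\theta)\ge2$, we choose a leg whose round is $r_+$. This is possible by Lemma III.3.i.

Set $\mathcal N_\theta=\sum_{\kappa\in\theta}\mathcal N_\kappa$. By Lemma II.2, Lemma III.6.i and Corollary A.2,
$$w(\theta)\,|\langle\phi,W_\theta\phi\rangle|\le6w(\theta)\,\|\mathcal N_{\kappa(\theta)}^{1/2}\phi\|\,\|\mathcal N_\theta^{1/2}\phi\|\le\sum_\kappa c_{\theta\kappa}\langle\phi,\mathcal N_\kappa\phi\rangle,\tag{III.4}$$
where
$$c_{\theta\kappa}=3w(\theta)\big(2^{d/2}\,\mathbf 1_{\kappa=\kappa(\theta)}+2^{-d/2}\,\mathbf 1_{\kappa\in\theta}\big).$$
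By Lemma III.6.ii, at most $2B_d$ types of spread $d$ have $\kappa(\theta)=\kappa$. Since $w\le2^{1-d}$,
$$\sum_\theta c_{\theta\kappa}\le K_0:=18\sum_{d\ge0}2^{-d/2}B_d<\infty\qquad\text{for every }\kappa.\tag{III.5}$$

*The energy estimate.* List $\Theta$ in order as $\theta_1,\theta_2,\dots$, and set $\theta(\tau)=\theta_j$ for $j-1<\tau<j$. Then $F(z)=\langle\Omega,\phi\rangle$, where $\phi$ is the final value of the solution of
$$\phi'=z\,w(\theta(\tau))\,W_{\theta(\tau)}\,\phi$$
that starts at $\Omega$, with the two terminal operators applied at the appropriate integer times. Set
$$b_\kappa(\tau)=\frac1{K_0}\int_0^\tau c_{\theta(\tau')\kappa}\,d\tau',\qquad U(\tau)=\exp\Big(-\sum_\kappa b_\kappa(\tau)\mathcal N_\kappa\Big).$$
By (III.5), $0\le b_\kappa\le1$. Conjugation by $U$ multiplies $a_{\kappa,k}$ by $e^{b_\kappa}$ and $a^*_{\kappa,k}$ by $e^{-b_\kappa}$. So it multiplies $W_\theta$ by a positive number that is at most $e^3$. By (III.4),
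$$\frac12\frac d{d\tau}\|U\phi\|^2\le\Big(e^3|z|-\frac1{K_0}\Big)\sum_\kappa c_{\theta(\tau)\kappa}\langle U\phi,\mathcal N_\kappa U\phi\rangle\le0$$
when $|z|\le(e^3K_0)^{-1}$. Each terminal operator increases $\|U\phi\|$ by at most a factor $e$. Since $U\Omega=\Omega$, we obtain $|F(z)|\le e^2$ on this disc.

By Cauchy's estimate, (III.3) is at most $e^2(e^3K_0)^n$ in absolute value. Let $\Theta$ increase to the set of all vertex types, and sum over the at most $120^2$ pairs of terminal types. Proposition III.5 gives (III.2).

*The factors at the terminals.* If $T_f$ or $T_g$ vanishes, so does $G_n(f,g)$. Otherwise scale $f$ and $g$ so that $\|T_f\|_2=\|T_g\|_2=1$. Adjoin generators $\eta_1,\eta_2,\zeta_1,\zeta_2$ whose only nonzero covariances are $C(\zeta_j,\eta_j)=-C(\eta_j,\zeta_j)=1$. Replace $W$ by
$$W+4\eta_1\sum(T_f)_{bcd}\xi_b\xi_c\xi_d+4\eta_2\sum(T_g)_{bcd}\xi_b\xi_c\xi_d .$$
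The new antisymmetric kernel has spectral norm at most 9. Let the terminals carry $\zeta_1$ and $\zeta_2$. The $\eta_j$ can contract only with the terminals, and these are attached to different vertices. So every irreducible graph keeps its value. Now apply (III.2) to the enlarged system. ∎

## IV. Partition Functions

### IV.1 The two point function

We use the notation of Theorem II.5 and set $H=M_h/2+\lambda V_T$. Where $Z(\lambda)\ne0$, let $\langle\,\cdot\,\rangle=\operatorname{tr}(e^{-\beta H}\,\cdot\,)/Z(\lambda)$, and define
$$S_{ab}(\tau)=\langle e^{\tau H}\psi_ae^{-\tau H}\psi_b\rangle,\qquad\hat S(\omega)=\int_0^\beta e^{-i\omega\tau}S(\tau)\,d\tau,\qquad\gamma_{ab}=\tfrac12\langle[\psi_a,\psi_b]\rangle .$$
Here $\omega\in\frac\pi\beta(2\mathbb Z+1)$. With symmetric summation, $\gamma=\beta^{-1}\sum_\omega\hat S(\omega)$. At $\lambda=0$ we have $\hat S=(i\omega+h)^{-1}$.

Set $\rho(\omega)=(\omega^2+g^2)^{1/2}$. Since $\rho\ge\max(m,|\omega|)$ and $m\ge\pi/\beta$,
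$$\beta^{-1}\sum_\omega\rho^{-p}\le Km^{1-p}\qquad\text{for }\tfrac54\le p\le2.\tag{IV.1}$$
For $k\in\mathcal A$ with $\|k\|<m/2$, the propagator $P(\omega)=(i\omega+h+k)^{-1}$ obeys $\|P\|\le2/\rho$. Write the sum of the irreducible two point graphs with propagator $P$ and interaction $\lambda V_T$ as $PAP$, where $A=A(\omega;\lambda,k)$.

**Lemma IV.1.** *For $|\lambda|\|T\|<cm$ and $\|k\|<m/2$, the series for $A$ converges to an analytic function of $(\lambda,k)$, and $\|A(\omega)\|\le m^{3/2}\rho(\omega)^{-1/2}$.*

**Proof.** Expand the Grassmann field as $\beta^{-1/2}\sum_\omega e^{i\omega\tau}\rho(\omega)^{-1/2}\xi_{a,\omega}$. The covariance of the $\xi_{a,\omega}$ is $\delta_{\omega+\omega',0}\,\rho(\omega)P(\omega)$, and its norm is at most 2. The vertex is $-\lambda\,T\otimes\Lambda$, where
$$\Lambda_{\omega_1\omega_2\omega_3\omega_4}=\beta^{-1}\,\delta_{\omega_1+\omega_2+\omega_3+\omega_4,0}\ (\rho_1\rho_2\rho_3\rho_4)^{-1/2},\qquad\rho_j=\rho(\omega_j).$$

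The matrix $\Lambda_{\{1,2\}}$ is a direct sum of rank one blocks. By the Cauchy–Schwarz inequality, each has norm at most $\beta^{-1}\sum\rho^{-2}\le K/m$.

The rows of $\Lambda_{\{1\}}$ have disjoint supports. If $\rho_4$ is the largest of $\rho_2,\rho_3,\rho_4$, then $\rho_4\ge\rho_1/3$, and therefore
$$(\rho_2\rho_3\rho_4)^{-1}\le\sqrt3\,\rho_1^{-1/2}(\rho_2\rho_3)^{-5/4}.$$
By symmetry and (IV.1), the row with index $\omega$ has squared norm at most $Km^{-1/2}\rho(\omega)^{-3/2}$. In particular $\|\Lambda\|\le K/m$.

Restrict the frequencies to $|\omega|\le\omega_{\max}$, which preserves these bounds. By Theorem II.9, the term of order $n\ge2$ in $A(\omega)$ has norm at most
$$\rho\,(K|\lambda|\|T\|)^n\,m^{2-n}\,m^{-1/2}\rho^{-3/2}=\big(K|\lambda|\|T\|/m\big)^n\,m^{3/2}\rho^{-1/2}.$$
As $\omega_{\max}\to\infty$, the propagator converges boundedly at unequal times, because it has bounded variation. An irreducible graph has no edge from a vertex to itself, so its value converges by dominated convergence. Now sum over $n$. ∎

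Let $V^{(a)}$ be the sum of those terms of $V_T$ that contain $\psi_a$.

**Proposition IV.2.** *If $|\lambda|(\|T\|+\mathfrak h)<cm$, then $Z(\lambda)\ne0$ and $|\lambda\langle V^{(a)}\rangle|\le Km$ for all $a$. If $h=0$, the same holds under the sole condition $|\lambda|\|T\|<cm$.*

**Proof.** First let $\lambda$ lie in a small neighbourhood of zero, which may depend on everything. The Taylor series of $S$ is the sum of all connected two point graphs.

Join the terminals of such a graph by an auxiliary edge, and consider the 2-connected block that contains this edge. All degrees are even, so each vertex of the block has two or four legs in the block. A vertex with two legs in the block carries, on its other legs, an arbitrary connected two point graph at equal times. These graphs sum to $\gamma$. Such vertices therefore add the term $6\lambda M_{T[\gamma]}$ to the quadratic part. Erasing them from the block leaves a single line or an irreducible graph. Hence
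$$\hat S=P+PAP\qquad\text{with }k=12\lambda T[\gamma].\tag{IV.2}$$

We now continue $k$ analytically. Set $\Phi(\lambda,k)=\beta^{-1}\sum_\omega(P+PAP)$, which lies in $\mathcal A$. We have
$$\beta^{-1}\sum_\omega(i\omega+h)^{-1}=\tfrac12\tanh(\beta h/2),\qquad\|P-(i\omega+h)^{-1}\|\le m\rho^{-2}.$$
By Lemma IV.1 and (IV.1), $\Phi$ is analytic and $\|\Phi\|\le K$. For small $c$, the map $k\mapsto12\lambda T[\Phi(\lambda,k)]$ sends the ball of radius $m/2$ in $\mathcal A$ into the ball of radius $m/16$. By Cauchy's estimate it is a contraction on the ball of radius $m/4$. Its fixed point $k(\lambda)$ is analytic in the whole disc, and it agrees with the $k$ of (IV.2) near zero.

If $h=0$, this step is not needed. The linear antiautomorphism that fixes each $\psi_a$ preserves $\operatorname{tr}$ and $V_T$, and it changes the sign of $[\psi_a,\psi_b]$. So $\gamma=0$, and we take $k(\lambda)=0$.

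Since $[V_T,\psi_a]\psi_a=V^{(a)}$, the equation of motion gives
$$\lambda\langle V^{(a)}\rangle=\big((\partial_\tau+h)S\big)_{aa}(0+).$$
By (IV.2), the Fourier coefficients of $(\partial_\tau+h+k)S$ on $(0,\beta)$ are $P^{-1}\hat S-1=AP$. They are absolutely summable. Also $S(0+)=\gamma+\frac12$ and $k_{aa}=0$. So, for small $\lambda$,
$$\lambda\langle V^{(a)}\rangle=\Big(\beta^{-1}\sum_\omega AP-k\,\Phi(\lambda,k)\Big)_{aa}\qquad\text{at }k=k(\lambda).\tag{IV.3}$$
The right side is analytic in the whole disc and vanishes at zero. By Lemma IV.1 and (IV.1), it is bounded by $Km$.

It follows that
$$Z'/Z=-\tfrac\beta4\sum_a\langle V^{(a)}\rangle\tag{IV.4}$$
has no pole in the disc. Thus $Z$ has no zero there, and (IV.3) holds throughout. ∎

### IV.2 Proof of Theorems II.3 and II.5

Theorem II.5 follows from Proposition IV.2, (IV.4) and the Schwarz lemma.

For Theorem II.3 take $h=0$ and $\beta=1$. By Proposition IV.2 there is a $c_0$ such that $Z(T,0)\ne0$ and $|\langle V^{(a)}\rangle|\le K$ whenever $\|T\|<c_0$. The function $\lambda\partial_\lambda\log Z(\lambda T,0)$ is bounded by $KN$ for $|\lambda|\|T\|<c_0$. It vanishes to second order at zero, because $\operatorname{tr}V_T=0$. The Schwarz lemma gives the first inequality.

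Next adjoin two generators, and define $T_z$ by
$$V_{T_z}=V_T+z\,\psi_{N+1}\psi_{N+2}M_u .$$
Then $\|T_z\|\le\|T\|+|z|\|u\|_2$. The element $\psi_{N+1}\psi_{N+2}$ commutes with $V_T$ and $M_u$, and its eigenvalues are $\pm i/2$. The antiautomorphism used above shows that $Z(T,u)$ is even in $u$. Hence
$$Z(T_z,0)=Z(T,izu/2).$$
For $\|T\|<c_0/2$ and $|z|\|u\|_2<c_0/2$ this function does not vanish, and
$$|z\,\partial_z\log Z(T_z,0)|=|\langle V^{(N+1)}\rangle|\le K .$$
The function on the left is even in $z$ and vanishes at zero. Apply the Schwarz lemma and set $z=-2i$. ∎

## V. Applications and Optimality

The first application uses Barvinok's method of truncating the logarithm [Ba].

**Corollary V.1.** *Let $c$ be as in Theorem II.3, and let $\|T\|\le c/2$. Then $\log Z(T,0)$ can be computed deterministically, to within $\varepsilon\in(0,1)$, in $N^{O(\log(N/\varepsilon))}$ arithmetic operations.*

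**Proof.** By Theorem II.3, the $n$th Taylor coefficient of $\log Z(\lambda T,0)$ is at most $KN2^{-n}$ in absolute value. So $O(\log(N/\varepsilon))$ coefficients suffice. The first $n$ of them are determined by $\operatorname{tr}V_T^j$, $j\le n$. Each of these is a sum of at most $N^{4j}$ explicit terms. ∎

This includes all Ising models and all spin ½ pair Hamiltonians in zero field with small $\|J\|$.

**Example V.2 (Dipoles).** The kernel $|x|^{-3}(\delta_{\alpha\alpha'}-3x_\alpha x_{\alpha'}|x|^{-2})$ on $\mathbb Z^3\setminus\{0\}$ is not summable. It is a discrete Calderón–Zygmund kernel, so it defines a bounded operator on $\ell^2$. Restriction to a finite set of sites does not increase the norm.

For quantum dipoles in zero field, the free energies per site are therefore analytic and uniformly bounded in one disc $|\beta|<\beta_0$, for all finite sets of sites. By Montel's theorem every thermodynamic limit is analytic there. The same holds for every pair interaction with bounded Fourier transform.

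**Example V.3 (A tensor model).** The model of Klebanov and Tarnopolsky [KT] has $N=L^3$ generators. Its interaction is the antisymmetrization of
$$L^{-3/2}\sum\psi_{abc}\,\psi_{ab'c'}\,\psi_{a'bc'}\,\psi_{a'b'c}.$$
Before scaling and antisymmetrization, the tensor is a product of six Kronecker deltas, one for each pair of legs. A delta contributes $\sqrt L$ to the norm of $T_I$ if both its legs are on the same side of $I$, and contributes 1 otherwise. Hence $\|T\|\le1$ after scaling.

By Theorem II.3, the functions $L^{-3}\log Z(\lambda T,0)$ are analytic and uniformly bounded in $|\lambda|<c$. It is known that each of their Taylor coefficients converges, as $L\to\infty$, to the sum of the melonic vacuum graphs of that order [CT, KT]. By Vitali's theorem, the functions themselves converge in this disc to the sum of the melonic series.

Finally we show that no weaker norm can replace $\|T\|$, if it is to be independent of the basis and of the size of the system.

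**Proposition V.4.** *Let $\nu$ be a norm on real antisymmetric four-legged tensors, given for every $N$. Assume that, for all real rectangular matrices $X_a$,*
$$\nu(T\oplus\dots\oplus T)\le\nu(T),\qquad\nu\big(\operatorname{Ant}(X_1\otimes\dots\otimes X_4)T\big)\le\nu(T)\prod_a\|X_a\|.$$
*If $Z(\lambda T,0)\ne0$ whenever $|\lambda|\nu(T)<1$, then $\|T\|\le8\pi\,\nu(T)$ for all $T$.*

**Proof.** Let $T\neq0$. Let $I=\{1,\dots,p\}$ with $p\in\{1,2\}$, and let $n\ge4$ be even. Place $n$ vertices on a ring. Join consecutive vertices alternately by their legs in $I$ and by their other legs. Give each edge its own $N$ generators. Let $V_i$ be the quartic form with kernel $T$ in the generators of the four edges at $i$.

For signs $\epsilon_i$, the tensor of $H_\epsilon=\sum_i\epsilon_iV_i$ is obtained from $T^{\oplus n}$ by matrices $X_a$ of norm $\sqrt2$. So $\operatorname{tr}e^{-\lambda H_\epsilon}\ne0$ for $|\lambda|<R=1/(4\nu(T))$. The real part of its logarithm is at most $nR\|V_1\|$ there. By the Borel–Carathéodory inequality, the $n$th Taylor coefficient of the logarithm is at most $2n\|V_1\|R^{1-n}$ in absolute value.

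Average this coefficient against $\prod_i\epsilon_i$. Only the ring graph survives. The propagator is $\frac12\operatorname{sgn}(\tau-\tau')$, so the absolute value of the average is
$$4^{-n}\operatorname{Tr}(T_IT_I^*)^{n/2}\ \Big|\int_{[0,1]^n}\prod_i\operatorname{sgn}(\tau_i-\tau_{i+1})^p\,d\tau\Big|.$$
For $p=2$ the integral is 1. For $p=1$ it is $\sum_\omega(2/i\omega)^n$ with $\omega\in\pi(2\mathbb Z+1)$, which has modulus at least $(2/\pi)^n$. Therefore
$$\big(\|T_I\|/2\pi\big)^n\le2n\|V_1\|R^{1-n}.$$
The operator norm $\|V_1\|$ does not depend on $n$. Let $n\to\infty$. ∎

## Appendix A. Pauli Bounds

Let $a_i,a_i^*$ be finitely many fermionic annihilation and creation operators, with number operator $\mathcal N$. The anticommutator of two cubic polynomials has degree at most four. This cancellation was used by Bell [Be] and Christiansen [C] to bound reduced density matrices. Hastings and O'Donnell [HO] use the cubic operators $[H,\psi_a]$ to bound quartic Hamiltonians. We need the following version.

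**Proposition A.1.** *Let $\|T\|\le1$, with $T$ not necessarily antisymmetric. Set $Y_i=\sum_{j,k,l}T_{ijkl}\,a_j^*a_ka_l$. Then*
$$\sum_i\big(Y_i^*Y_i+Y_iY_i^*\big)\le32\,\mathcal N .$$

**Proof.** Set $Q(T)=\sum T_{ijkl}\,a_i^*a_j^*a_ka_l$. Let $q_n$ be the supremum, over $\|T\|\le1$, of the norm of $Q(T)$ on the $n$ particle space. It is finite because there are finitely many modes.

Bring $\sum_i\{Y_i^*,Y_i\}$ into normal order. The two terms of degree six cancel. There is no constant term, because $Y_i$ and $Y_i^*$ both annihilate the vacuum. The remaining terms are as follows.

- Five terms have one contraction: one from $Y_i^*Y_i$ and four from $Y_iY_i^*$. Each is $\pm Q(T')$, where $T'$ is a contraction of $T$ with $\bar T$ over two legs.
- Two terms have two contractions. Each is $\pm\sum B_{jk}a_j^*a_k$, where $B$ is a contraction of $T$ with $\bar T$ over three legs.

By Lemma II.2, $\|T'\|\le1$ and $\|B\|\le1$. So on the $n$ particle space
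$$\sum_i\{Y_i^*,Y_i\}\le5q_n+2n .$$

On the other hand, $Q(T)=\sum_ia_i^*Y_i$. For unit vectors $\phi,\phi'$ in the $n$ particle space,
$$|\langle\phi,Q(T)\phi'\rangle|^2\le\sum_i\|a_i\phi\|^2\ \sum_i\|Y_i\phi'\|^2\le n(5q_n+2n).$$
Thus $q_n^2\le5nq_n+2n^2$, which implies $q_n\le6n$. ∎

**Corollary A.2.** *Let $\|T\|\le1$ and $W=\sum T_{k_1k_2k_3k_4}\,a^\#_{1,k_1}a^\#_{2,k_2}a^\#_{3,k_3}a^\#_{4,k_4}$. Here the four legs use disjoint sets of modes, with number operators $\mathcal N_1,\dots,\mathcal N_4$, and each leg either creates or annihilates. Suppose that the legs other than $j$ include both kinds. Then*
$$|\langle\phi,W\phi\rangle|\le6\,\|\mathcal N_j^{1/2}\phi\|\ \|(\mathcal N_1+\dots+\mathcal N_4)^{1/2}\phi\| .$$

**Proof.** Passing to the adjoint if necessary, we may assume that leg $j$ creates. The four factors anticommute. So $W=\sum_ka^*_{j,k}X_k$, where either the $X_k$ or the $X_k^*$ have the form of the $Y_k$ in Proposition A.1. Apply that proposition in the Fock space of the four sets of modes. It gives $\sum_kX_k^*X_k\le32(\mathcal N_1+\dots+\mathcal N_4)$. The claim follows from the Cauchy–Schwarz inequality. ∎

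## Notation

| Symbol | Description | Reference |
|---|---|---|
| $T_I$, $\Vert T\Vert$ | matrices of a tensor, spectral norm | Definition II.1 |
| $V_T$, $M_u$ | quartic and quadratic Hamiltonians | §I, §II.2 |
| $\mathcal A$, $\mathfrak h$ | invariant matrices, Hartree bound | Definition II.4 |
| $G_n(f,g)$ | sum of the irreducible graphs | §II.3 |
| $\delta(i)$, $p(i)$, $\ell_r(i)$ | generation, parent, letter | §III.1 |
| $\kappa$, $\theta$ | species of an edge, type of a vertex | Definition III.4 |
| $d(\theta)$, $w(\theta)$ | spread, weight | Definition III.4 |
| $m$, $\rho(\omega)$ | energy scales | Theorem II.5, §IV.1 |
| $P$, $A$ | propagator, amputated irreducible sum | §IV.1 |
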